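\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\size}[1]{\left|#1\right|}
\newcommand{\form}[2]{\left\langle #1,#2\right\rangle}

\title[The modular eta correspondence]{On the eta correspondence for modular representations of finite classical groups}
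\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a symplectic, special unitary or orthogonal group of Witt index $n$ over $\F_q$, and let $\K$ be an algebraically closed field whose characteristic does not divide $q$. We classify the irreducible $\K$-representations of $G$ whose rank, in the sense of Gurevich--Howe, is at most $n-1$ (at most $n-2$ if $G$ is orthogonal or $q=2$). The oscillator representation puts them in bijection with the irreducible $\K$-representations of the smaller members of dual pairs. This proves the exhaustion conjecture of Gurevich--Howe for these groups in every non-defining characteristic. In particular, we classify all irreducible $\K$-representations of dimension up to roughly $\size{G}^{1/4}$. We also estimate their dimensions and show that the bijection preserves decomposition numbers. The proof uses no Deligne--Lusztig theory.
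\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Representations of small dimension control many questions about finite simple groups. The complex ones give the main terms in character sums, and the modular ones enter the classification of maximal subgroups; see~\cite{Tiep}. For groups of Lie type in non-defining characteristic, Landazuri--Seitz~\cite{LS} bounded the dimension of a non-trivial representation from below. The representations just above this bound were determined by Hiss--Malle~\cite{HM}, Guralnick--Magaard--Saxl--Tiep~\cite{GMST}, Guralnick--Tiep~\cite{GT} and Magaard--Malle~\cite{MM}. For example, let $q$ be odd and $n \ge 2$. By~\cite{GMST}, an irreducible representation of $\Sp_{2n}(\F_q)$ of dimension less than $(q^n-1)(q^n-q)/(2q+2)$ is trivial or is a Weil representation. As far as we know, the available classifications for symplectic, unitary and orthogonal groups in arbitrary non-defining characteristic all stop at dimensions of size $q^{O(n)}$.

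For complex representations there is a systematic picture. Howe~\cite{Howe} and Li~\cite{Li} attached a rank to each unitary representation of a classical group over a local field, and showed that the representations of low rank are theta lifts. Gurevich--Howe~\cite{GH17, GH20} carried this notion over to finite fields. They constructed representations of low rank by their \emph{eta correspondence}, and conjectured that there are no others. This is the \emph{exhaustion conjecture}. For complex representations of symplectic groups with $q$ odd it was proved by Kriz~\cite{Kriz}. See Pan~\cite{Pan} and Guralnick--Larsen--Tiep~\cite{GLT1, GLT2} for closely related results on complex characters. These works draw on Lusztig's classification of irreducible characters, which has no counterpart in arbitrary non-defining characteristic.

General linear groups are much better understood. Their modular representations of small dimension can be read off from Dipper--James theory~\cite{BK}. Their oscillator representation is a space of functions on matrices, and a theorem of Kov\'acs~\cite{Kovacs} splits $\K[\Mat_n(\F_q)]$, rank by rank, into matrix algebras over the group algebras $\K[\GL_r(\F_q)]$. Harman--Snowden--Zelingher~\cite{HSZ} made the splitting explicit. Zelingher~\cite{Zelingher} then obtained a Godement--Jacquet functional equation for all irreducible representations in non-defining characteristic. He showed that its singular terms are degenerate non-abelian Gauss sums, whose vanishing is governed by the strict tensor co-rank of Gurevich--Howe~\cite{GH21}. Our starting point is the question of what replaces this rank-by-rank picture for the other classical groups.

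To state the answer, let $\F$ be a field with $q$ elements, and let $\K$ be an algebraically closed field whose characteristic does not divide $q$. Let $V$ be a non-degenerate symplectic, unitary or quadratic space of Witt index $n$, and let $W$ be a non-degenerate space of the dual type, with full isometry group $\U(W)$. If $q$ is even, quadratic spaces are taken to have even dimension. We use the following notation.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$V$ & $G$ & $W$ & $Q$ & $z(n)$ \\ \hline
symplectic & $\Sp(V)$ & quadratic & $q$ & $n(n+1)/2$ \\
unitary & $\SU(V)$ & unitary & $q^2$ & $n^2$ \\
quadratic & $\Omega(V)$ & symplectic & $q$ & $n(n-1)/2$
\end{tabular}
\end{center}
Put $n_0 = n-2$ if $V$ is quadratic or $q=2$, and $n_0 = n-1$ otherwise. We assume that $n_0 \ge 0$.

Each isotropic subspace $S \subset V$ determines an abelian unipotent subgroup $Z_S \subset G$, whose characters are indexed by the forms of the dual type on $S$. The \emph{rank} of a representation of $G$ is the largest rank of a form that occurs in it. We call a representation \emph{small} if its rank is at most $n_0$. Let $\omega_W$ be the oscillator representation of $G \times \U(W)$ over $\K$. Our main result is the following (Theorem~\ref{thm:classification}).

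\begin{theorem}\label{thm:intro-classification}
Suppose that $\dim W = r \le n_0$, and let $\sigma$ be an irreducible $\K$-representation of $\U(W)$. Then $(\omega_W \otimes \sigma)^{\U(W)}$ has exactly one composition factor of rank $r$, which we denote by $\eta(W,\sigma)$. The map $(W,\sigma) \mapsto \eta(W,\sigma)$ is a bijection from the isomorphism classes of such pairs onto the isomorphism classes of small irreducible $\K$-representations of $G$.
\end{theorem}

Rank and dimension are tightly linked. Thus we obtain a classification by dimension, up to a bound of size $\size{G}^{1/4+o(1)}$ as $n \to \infty$ (Theorems~\ref{thm:dimension} and~\ref{thm:threshold}).

\begin{theorem}\label{thm:intro-dimension}
Every irreducible $\K$-representation of $G$ of dimension at most $q^{z(n)}/24$ is isomorphic to exactly one $\eta(W,\sigma)$. If $\dim W = r \le n_0$, then
\begin{displaymath}
1 - Q^{r-n} \le \frac{\dim \eta(W,\sigma)}{D(W,\sigma)} \le \frac{1}{1-Q^{r-n}}, \qquad \text{where } D(W,\sigma) = \frac{Q^{\frac{r \dim V}{2}}}{\size{\U(W)}} \dim \sigma.
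\end{displaymath}
\end{theorem}

The bijection comes from an equivalence of categories, which plays the role of the theorem of Kov\'acs. Let $\Rep_{\le r}(G)$ be the category of finite-dimensional $\K$-representations of rank at most $r$. The next statement is contained in Theorems~\ref{thm:classification} and~\ref{thm:decomposition}.

\begin{theorem}\label{thm:intro-category}
For $0 \le r \le n_0$ there is an equivalence
\begin{displaymath}
\Rep_{\le r}(G) \big/ \Rep_{\le r-1}(G) \simeq \prod_{\dim W = r} \Rep(\U(W)),
\end{displaymath}
where $W$ runs over isometry classes. Moreover, $\eta$ preserves decomposition numbers. Thus, for every prime $\ell \nmid q$, the $\ell$-modular decomposition matrix of $\U(W)$ is a submatrix of that of $G$.
\end{theorem}

We also estimate Brauer character ratios of small representations (Corollary~\ref{cor:ratios}). For symplectic groups we show that the Weyl element acts between their Fourier coefficients of top rank by orthogonal analogues of the Gauss sums in~\cite{Zelingher} (Corollary~\ref{cor:gauss}). We do not compute the exact dimension of $\eta(W,\sigma)$, or the decomposition numbers between different ranks.

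The proof has two steps. Let $A$ be the largest quotient of $\K[G]$ whose modules have rank at most $r$, and let $E$ be the idempotent attached to a non-degenerate form on an $r$-dimensional isotropic subspace. We compute the corner algebra $EAE$. In the first step we determine the part of it that is spanned by the stabilizer of $E$. The idea here is Howe's~\cite{Howe}: the bound on the rank forces a smaller classical group to act through the group algebra of a Heisenberg group. In the second step, which we believe to be new, we show that the other elements of $G$ contribute nothing more. To do so we walk from one maximal isotropic subspace to another, and choose each move so that no form of lower rank ever appears. The argument never divides by an integer other than a power of $q$, and this is why it works in every non-defining characteristic.

\section{The algebra of representations of bounded rank}\label{sec:algebra}

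All representations are finite-dimensional and have coefficients in $\K$. Fix a non-trivial character $\psi \colon \F \to \K^{\times}$. The definitions in this section are given for unitary spaces with $q$ arbitrary, and for symplectic and quadratic spaces with $q$ odd. The remaining cases are treated in Appendix~\ref{app:even}.

\subsection{Classical groups}\label{subsec:groups}
Let $\E$ be the field with $Q$ elements, and let $x \mapsto \bar{x}$ generate $\mathrm{Gal}(\E/\F)$. Then $V$ is an $\E$-vector space with a non-degenerate form that is linear in the first variable and satisfies $\form{v}{v'} = \epsilon \overline{\form{v'}{v}}$, where $\epsilon = \pm 1$. All linear maps below are $\E$-linear, and ``isotropic'' means totally isotropic. The subgroup $G = G(V)$ of the isometry group $\U(V)$ is cut out by the determinant and, in the quadratic case, the spinor norm.

\subsubsection{Unipotent subgroups}
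Let $S \subset V$ be an isotropic subspace. Let $N_S$ be the group of isometries that act trivially on $S$ and on $S^{\perp}/S$, and let $Z_S$ be the group of isometries that act trivially on $S^{\perp}$. Then $Z_S$ is central in $N_S$, the group $N_S$ lies in $G$, and $u \mapsto (u-1)|_{S^{\perp}}$ induces an isomorphism
\begin{equation}\label{eq:abelianization}
N_S/Z_S \cong \Hom(S^{\perp}/S, S).
\end{equation}

Let $V' \subset V$ be a non-degenerate subspace of Witt index at least $n-n_0$. We regard $\U(V')$ as a subgroup of $\U(V)$. We will use Witt's theorem and the following standard facts, for which see~\cite{Taylor}:
\begin{equation}\label{eq:standard}
G \cap \U(V') = G(V'), \qquad \U(V) = G \cdot \U(V'), \qquad G(V') = \left\langle Z_S \mid S \subset V' \text{ isotropic} \right\rangle.
\end{equation}
The last one says that $G(V')$ is generated by long root elements. The exception $\SU_3(2)$ is excluded by the definition of $n_0$.

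\subsubsection{Forms and idempotents}
If $s_1,\dots,s_k$ is a basis of $S$, then $Z_S$ consists of the maps
\begin{displaymath}
z_a(v) = v + \sum_{i,j} a_{ij} \form{v}{s_j} s_i, \qquad \text{where } a_{ij} = -\epsilon \bar{a}_{ji}.
\end{displaymath}
By a \emph{form} on $S$ we mean a sesquilinear form $B$, possibly degenerate, with $B(s,s') = -\epsilon \overline{B(s',s)}$. The formula
\begin{displaymath}
\psi_B(z_a) = \psi\Big(\sum_{i,j} a_{ij} B(s_i,s_j)\Big)
\end{displaymath}
does not depend on the basis, and it identifies the forms on $S$ with the characters of $Z_S$. Let $E_{S,B} \in \K[Z_S]$ be the idempotent of $\psi_B$. For $g \in G$ and for isotropic subspaces $S \subset S'$ we have
\begin{equation}\label{eq:idempotents}
g E_{S,B} g^{-1} = E_{gS,gB}, \qquad E_{S,B} = \sum_{B'|_S = B} E_{S',B'}.
\end{equation}

We record two more properties.
\begin{enumerate}
\item[(P1)] Let $R \subset S$, and choose a basis of $S$ that contains a basis of $R$. Let $Z_{R,S}$ consist of the $z_a$ such that $a_{ij} = 0$ unless $s_i \in R$ or $s_j \in R$. Then $Z_{R,S} \subset Z_S \cap N_R$, and $\psi_B$ is trivial on $Z_{R,S}$ if and only if $R$ lies in the radical of $B$.
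\item[(P2)] If $B$ is non-degenerate, then $\K[N_S]E_{S,B}$ is a full matrix algebra of dimension $\size{\Hom(S^{\perp}/S,S)}$.
\end{enumerate}
Property (P1) is immediate from the formulas. Property (P2) is the Stone--von Neumann theorem: the algebra is a twisted group algebra of the group \eqref{eq:abelianization}, and its commutator pairing comes from the tensor product of $B$ with the form on $S^{\perp}/S$, so it is non-degenerate.

\subsubsection{Rank}
The \emph{rank} of a non-zero representation $\pi$ of $G$ is
\begin{displaymath}
\rk \pi = \max \left\{ \rk B \mid E_{S,B} \pi \ne 0 \right\},
\end{displaymath}
where $S$ runs over all isotropic subspaces. By \eqref{eq:idempotents}, the maximum is attained with $\dim S = n$. Since $\pi \mapsto E_{S,B}\pi$ is exact, the rank of $\pi$ is the largest rank of a composition factor.

\subsection{Oscillator representation}\label{subsec:oscillator}
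Let $W$ be an $\E$-vector space with a non-degenerate form $b$ of sign $-\epsilon$. The following well-known properties are all that we need.

\begin{proposition}\label{prop:oscillator}
There is a representation $\omega_W$ of $\U(V) \times \U(W)$, together with a decomposition $\omega_W = \bigoplus_{T \in \Hom(S,W)} \omega_T$ for each isotropic subspace $S \subset V$, such that the following hold.
\begin{enumerate}
\item We have $(g,h)\omega_T = \omega_{hTg^{-1}}$, and $\omega_{T'} \subset \omega_T$ whenever $T'$ extends $T$.
\item We have $\dim \omega_T = \size{\Hom(S^{\perp}/S,W)}^{1/2}$.
\item The group $Z_S$ acts on $\omega_T$ by $\psi_{T^{\ast}b}$, where $T^{\ast}b$ is the pullback of $b$ to $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
The space $\Hom(V,W)$ has a symplectic or unitary form that is preserved by $\U(V) \times \U(W)$. In characteristic zero, let $\omega_W$ be the Weil representation of the semidirect product of its isometry group with its Heisenberg group~\cite[Theorems 2.4 and 3.3]{Gerardin}. The subspace $\Hom(V/S^{\perp},W)$ is isotropic, with orthogonal complement $\Hom(V/S,W)$. It is therefore canonically an abelian subgroup of the Heisenberg group, and its characters are indexed by $\Hom(S,W)$. Let $\omega_T$ be the corresponding eigenspaces. This gives (1) and (2). Part (3) is the usual formula of the mixed Schr\"odinger model, once the central character is suitably scaled. Indeed, $Z_S$ acts trivially on $\omega_0$, and $\omega_T$ is the translate of $\omega_0$ by any extension of $T$ to $V$.

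In characteristic $\ell > 0$, reduce a lattice that is stable under the semidirect product. The order of the Heisenberg group is prime to $\ell$, so the eigenspace decompositions survive reduction.
\end{proof}

If $\dim W = r$, then $T^{\ast}b$ has rank at most $r$, with equality if and only if $T$ is surjective. In particular, $\rk \omega_W \le r$.

\subsection{Corner algebra I: elements that stabilize a frame}
For the rest of this section fix $0 \le r \le n_0$ such that non-degenerate forms of dimension $r$ exist. Let $A$ be the quotient of $\K[G]$ by the two-sided ideal generated by the $E_{S,B}$ with $\rk B > r$. The $A$-modules are the representations of rank at most $r$. We use the same symbols for elements of $\K[G]$ and for their images in $A$.

A \emph{frame} is a pair $\xi = (X,b)$, where $X \subset V$ is isotropic of dimension $r$ and $b$ is a non-degenerate form on $X$. Write $V = (X \oplus X^{\ast}) \perp V'$ with $X^{\ast}$ isotropic. Then $V'$ has Witt index $n-r \ge n-n_0$, so \eqref{eq:standard} applies to it. Together with Witt's theorem, this shows that two frames are $G$-conjugate if and only if their forms are isometric. It also shows that the stabilizer $J_{\xi}$ of $\xi$ in $G$ fits into an exact sequence
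\begin{equation}\label{eq:stabilizer}
1 \to G(V') \ltimes N_X \to J_{\xi} \to \U(X,b) \to 1.
\end{equation}
The idempotent $E_{\xi} = E_{X,b}$ commutes with $J_{\xi}$. Let $A_{\xi}$ be the image of $\K[J_{\xi}]E_{\xi}$ in $A$.

\begin{proposition}\label{prop:stabilizer}
Let $\xi = (X,b)$ be a frame and let $W = (X,b)$. Then $E_{\xi}\omega_W$ is a non-zero free $\K[\U(W)]$-module, and the action map
\begin{displaymath}
A_{\xi} \to \End_{\U(W)}(E_{\xi}\omega_W)
\end{displaymath}
is an isomorphism.
\end{proposition}
\begin{proof}
Put $m = \size{\Hom(V',W)}^{1/2}$. By Proposition~\ref{prop:oscillator},
\begin{equation}\label{eq:frame-part}
E_{\xi}\omega_W = \bigoplus_{T \in \U(W)} \omega_T,
\end{equation}
and $\U(W)$ permutes the summands simply transitively. So this module is free of rank $m$, and restriction to $\omega_{\id}$ identifies its endomorphism algebra with $\bigoplus_T \Hom_{\K}(\omega_{\id},\omega_T)$. The latter has dimension $m^2\size{\U(W)}$.

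By (P2), the algebra $\K[N_X]$ maps onto $\End_{\K}(\omega_{\id})$. By \eqref{eq:stabilizer}, for every $T$ there is an element of $J_{\xi}$ that carries $\omega_{\id}$ onto $\omega_T$. Hence the action map is surjective, and it remains to prove that $\dim A_{\xi} \le m^2 \size{\U(W)}$.

Let $H \subset A_{\xi}$ be the image of $\K[N_X]E_{\xi}$. It is a subalgebra of dimension at most $m^2$. By \eqref{eq:stabilizer} and \eqref{eq:standard}, it suffices to show that $zE_{\xi} \in H$ whenever $S' \subset V'$ is isotropic and $z \in Z_{S'}$. Put $S = X \oplus S'$. In $A$ we have
\begin{displaymath}
zE_{\xi} = \sum_B \psi_B(z) E_{S,B},
\end{displaymath}
where $B$ runs over the forms of rank $r$ on $S$ that extend $b$. Fix such a $B$. By (P1), the idempotent of $\K[Z_{X,S}]$ attached to the restriction of $\psi_B$ equals $\sum_{B'} E_{S,B'}$, where $B'$ runs over the forms such that $X$ lies in the radical of $B'-B$. All of these forms extend $b$, and they all define the same orthogonal complement of $X$ in $S$. Only $B$ vanishes on this complement, and the others have rank greater than $r$. So the idempotent equals $E_{S,B}$ in $A$. Since $Z_{X,S} \subset N_X$, we get $E_{S,B} \in H$, as required.
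\end{proof}

\subsection{Corner algebra II: general elements}
Our next goal is to prove that $E_{\xi}AE_{\xi} = A_{\xi}$.

A \emph{maximal pair} is a pair $\beta = (Y,B)$, where $Y \subset V$ is isotropic of dimension $n$ and $B$ is a form of rank $r$ on $Y$. Its \emph{radical} is the radical of $B$, which has dimension $n-r \ge 1$. For a frame $\xi = (X,b)$ we write $\xi \prec \beta$ if $X \subset Y$ and $B|_X = b$. The frames $\xi \prec \beta$ correspond to the complements of the radical in $Y$. If $Y$ is any maximal isotropic subspace containing $X$, then \eqref{eq:idempotents} gives the following identity in $A$:
\begin{equation}\label{eq:expansion}
E_{\xi} = \sum_{B \,:\, \xi \prec (Y,B)} E_{Y,B}.
\end{equation}

\subsubsection{Invariance under the radical}

\begin{proposition}\label{prop:radical}
Let $\beta = (Y,B)$ be a maximal pair with radical $R$. The following hold in $A$.
\begin{enumerate}
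\item For every $u \in N_R$ we have $uE_{\beta} = E_{\beta}u = E_{\beta}$.
\item Let $S \supset R$ be isotropic, and let $C$ be a form on $S$ whose radical does not contain $R$. Then $E_{\beta}E_{S,C} = E_{S,C}E_{\beta} = 0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Choose a frame $\xi = (X,b) \prec \beta$, put $W = (X,b)$, and write
\begin{displaymath}
V = V_1 \perp (R \oplus R^{\ast}), \qquad V_1 = (X \oplus X^{\ast}) \perp V_0,
\end{displaymath}
with $R^{\ast}$ and $X^{\ast}$ isotropic and $V_0$ anisotropic. There is an element $t \in G$ that is trivial on $V_1$, preserves $R$ and $R^{\ast}$, and has no non-zero fixed vector in $R$. Indeed, if $\dim R \ge 2$, let $t|_R$ be a matrix of determinant $1$ without the eigenvalue $1$. If $\dim R = 1$, then $V$ is not quadratic and $q > 2$, and we let $t|_R$ be a scalar in $\F^{\times}$ other than $1$.

We claim that $t$ acts on $E_{\beta}\omega_W$ by a scalar. This space is the sum of the $\omega_T$, where $T \colon Y \to W$ vanishes on $R$ and is an isometry on $X$. Each summand is preserved by $t$ and by the group $N_X \cap \U(V_1)$, which commutes with $t$. Each summand has dimension $\size{\Hom(V_0,W)}^{1/2}$, so this group acts irreducibly on it, by (P2) applied to $V_1$. Thus $t$ is a scalar on each summand. The scalars agree because $\U(W)$ permutes the summands transitively. This proves the claim.

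The groups $Z_Y$ and $\langle t \rangle$ lie in $J_{\xi}$, so $E_{\beta}$ and $tE_{\beta}$ lie in $A_{\xi}$. By Proposition~\ref{prop:stabilizer}, we conclude that $tE_{\beta} = cE_{\beta}$ in $A$ for some $c \in \K^{\times}$.

Both $t$ and $N_R$ stabilize $\beta$, so they commute with $E_{\beta}$. Hence $tut^{-1}u^{-1}E_{\beta} = E_{\beta}$ for all $u \in N_R$. Now $t$ is trivial on $R^{\perp}/R$ and $t-1$ is invertible on $R$. By \eqref{eq:abelianization}, these commutators therefore represent every element of $N_R/Z_R$. Finally, $Z_R$ fixes $E_{\beta}$ because $B|_R = 0$.

(2) By (P1), there is an element $u \in Z_S \cap N_R$ with $\psi_C(u) \ne 1$. By the first part, $E_{\beta}E_{S,C} = E_{\beta}uE_{S,C} = \psi_C(u)E_{\beta}E_{S,C}$, so this product is zero. The other product is treated in the same way.
\end{proof}

\subsubsection{Moving between frames}
For frames $\xi$ and $\xi'$, let $M(\xi,\xi') \subset A$ be the linear span of the elements $gE_{\xi'}$, where $g \in G$ and $g\xi' = \xi$. Thus $M(\xi,\xi) = A_{\xi}$, and $M(\xi,\xi') = 0$ if the two forms are not isometric. By \eqref{eq:idempotents},
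\begin{equation}\label{eq:composition}
M(\xi,\xi') M(\xi',\xi'') \subset M(\xi,\xi'').
\end{equation}
We also have
\begin{equation}\label{eq:transport}
E_{\beta} \in M(\xi,\xi') \qquad \text{whenever } \xi \prec \beta \text{ and } \xi' \prec \beta.
\end{equation}
To see this, let $R$ be the radical of $\beta$. By \eqref{eq:abelianization}, the group $N_R$ acts transitively on the complements of $R$ in $Y$, so $u\xi' = \xi$ for some $u \in N_R$. Then Proposition~\ref{prop:radical} gives $E_{\beta} = uE_{\beta} \in uA_{\xi'} \subset M(\xi,\xi')$.

\begin{theorem}\label{thm:corner}
For all frames $\xi$ and $\xi'$ we have $E_{\xi}AE_{\xi'} = M(\xi,\xi')$. In particular, $E_{\xi}AE_{\xi} = A_{\xi}$, and $E_{\xi}AE_{\xi'} = 0$ if the forms of $\xi$ and $\xi'$ are not isometric.
\end{theorem}
\begin{proof}
Clearly $M(\xi,\xi') \subset E_{\xi}AE_{\xi'}$. For $g \in G$ we have $E_{\xi}gE_{\xi'} = E_{\xi}E_{g\xi'}g$ and $M(\xi,g\xi')g = M(\xi,\xi')$. So it suffices to show that $E_{\xi}E_{\xi'} \in M(\xi,\xi')$ for all pairs of frames. By \eqref{eq:expansion}, we may replace $E_{\xi'}$ with $E_{\beta'}$ for a maximal pair $\beta' \succ \xi'$.

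Fix $\xi' \prec \beta' = (Y',B')$, and let $R'$ be the radical of $\beta'$. Call a frame $\xi$ \emph{good} if $E_{\xi}E_{\beta'} \in M(\xi,\xi')$. Call a maximal pair $\beta$ \emph{good} if $E_{\beta}E_{\beta'} \in M(\xi,\xi')$ for every $\xi \prec \beta$. We must prove that every frame is good. We will use three rules.
\begin{enumerate}
\item[(a)] A frame $\xi = (X,b)$ with $X \subset Y'$ is good. Indeed, $E_{\xi}E_{\beta'}$ equals $E_{\beta'}$ if $\xi \prec \beta'$ and is zero otherwise, so \eqref{eq:transport} applies.
\item[(b)] If some frame $\xi_0 \prec \beta$ is good, then $\beta$ is good. Indeed, for every $\xi \prec \beta$, the element $E_{\beta}E_{\beta'} = E_{\beta} \cdot E_{\xi_0}E_{\beta'}$ lies in $M(\xi,\xi_0)M(\xi_0,\xi')$ by \eqref{eq:transport}, so \eqref{eq:composition} applies.
\item[(c)] If all maximal pairs with underlying space $Y$ are good, then so is every frame $(X,b)$ with $X \subset Y$. This follows from \eqref{eq:expansion}.
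\end{enumerate}

We claim that a maximal pair $\beta = (Y,B)$ is good whenever $R' \not\subset Y$. We argue by induction on $d = n - \dim(Y \cap Y')$, which is at least $1$. Let $R$ be the radical of $\beta$.

Suppose first that $R \subset Y'$. The spaces $R$ and $R'$ have the same dimension, and they are different because $R' \not\subset Y$. So $R \not\subset R'$, and Proposition~\ref{prop:radical}(2) gives $E_{\beta}E_{\beta'} = 0$. Hence $\beta$ is good.

Now suppose that $R \not\subset Y'$. If $d = 1$, then $Y = R + (Y \cap Y')$. So some frame $\xi_0 \prec \beta$ lies in $Y'$, and $\beta$ is good by (a) and (b).

Let $d \ge 2$. Since $Y'$ is maximal isotropic and does not contain $R$, it is not orthogonal to $R$. Thus $Y' \cap R^{\perp}$ is a proper subspace of $Y'$, and the vectors outside this subspace span $Y'$. Fix $\rho \in R'$ with $\rho \notin Y$. Since $d \ge 2$, we can choose $y \in Y'$ with
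\begin{displaymath}
y \notin R^{\perp}, \qquad y \notin (Y \cap Y') + \E\rho.
\end{displaymath}
Put $Y_0 = Y \cap y^{\perp}$ and $Y_1 = Y_0 + \E y$. Then $Y_0$ is a hyperplane in $Y$ with $Y_0 + R = Y$, and $Y_1$ is maximal isotropic. Moreover,
\begin{displaymath}
Y_1 \cap Y' = (Y \cap Y') + \E y.
\end{displaymath}
This space has dimension $n-d+1$ and does not contain $\rho$. By induction, all maximal pairs with underlying space $Y_1$ are good. Since $Y_0 + R = Y$, some frame $\xi_0 \prec \beta$ lies in $Y_0 \subset Y_1$. It is good by (c), and then $\beta$ is good by (b). This proves the claim.

Finally, let $\xi = (X,b)$ be any frame. If $R' \subset X$, then $E_{\xi}E_{\beta'} = 0$ by Proposition~\ref{prop:radical}(2), because $R' \ne 0$ and $b$ is non-degenerate. Otherwise, choose two maximal isotropic subspaces whose intersection is $X$. One of them does not contain $R'$, so $\xi$ is good by the claim and (c).
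\end{proof}

\section{Results for small representations}\label{sec:results}

In this section we deduce the classification from Theorem~\ref{thm:corner} and derive its numerical consequences.

\subsection{The eta correspondence}
For a representation $\sigma$ of $\U(W)$, define a representation of $G$ by
\begin{displaymath}
\Theta(W,\sigma) = (\omega_W \otimes \sigma)^{\U(W)}.
\end{displaymath}
Its rank is at most $\dim W$. For $\K = \mathbb{C}$, the definition of $\eta$ in the next theorem is that of Gurevich--Howe~\cite{GH17, GH20}, up to passing to the dual of $\sigma$.

\begin{theorem}\label{thm:classification}
Let $0 \le r \le n_0$, and let $W$ run over the isometry classes of non-degenerate spaces of dimension $r$.
\begin{enumerate}
\item The functors $\Theta(W,-)$ induce an equivalence
\begin{displaymath}
\prod_W \Rep(\U(W)) \simeq \Rep_{\le r}(G) \big/ \Rep_{\le r-1}(G).
\end{displaymath}
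\item If $\sigma$ is irreducible, then $\Theta(W,\sigma)$ has exactly one composition factor $\eta(W,\sigma)$ of rank $r$, counted with multiplicity.
\item Every irreducible representation of $G$ of rank $r$ is isomorphic to $\eta(W,\sigma)$ for a unique $W$ and a unique irreducible $\sigma$.
\end{enumerate}
\end{theorem}
\begin{proof}
If there is no $W$ of dimension $r$, then no representation has rank $r$. This is clear when $V$ is quadratic, and the only other case is Proposition~\ref{prop:odd-rank}. So assume that some $W$ exists.

Fix an isotropic subspace $X$ of dimension $r$, and realize each $W$ as a frame $\xi_W$ with underlying space $X$. The idempotents $E_{\xi_W}$ are orthogonal. Let $E$ be their sum. Every frame is conjugate to some $\xi_W$, so an $A$-module is killed by $E$ if and only if its rank is less than $r$.

For any idempotent $E$ in a finite-dimensional algebra $A$, the functor $\pi \mapsto E\pi$ identifies the category of $A$-modules, modulo those killed by $E$, with the category of $EAE$-modules. It gives a bijection between the simple $A$-modules not killed by $E$ and the simple $EAE$-modules; see~\cite[Section 6.2]{Green}. By Theorem~\ref{thm:corner} and Proposition~\ref{prop:stabilizer},
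\begin{displaymath}
EAE \cong \prod_W \End_{\U(W)}(E_{\xi_W}\omega_W).
\end{displaymath}
Each $E_{\xi_W}\omega_W$ is a non-zero free $\K[\U(W)]$-module. By Morita theory, the functor $\sigma \mapsto (E_{\xi_W}\omega_W \otimes \sigma)^{\U(W)}$ is an equivalence from $\Rep(\U(W))$ onto the category of modules over the factor indexed by $W$. This functor is $\sigma \mapsto E\Theta(W,\sigma)$, because $E_{\xi_{W'}}\omega_W = 0$ for $W' \ne W$ by Proposition~\ref{prop:oscillator}(3). All three statements follow.
\end{proof}

In particular, the rank of a small irreducible representation is the least dimension of a space $W$ such that it is a composition factor of $\omega_W$.

\subsection{Decomposition numbers}
Let $\ell \nmid q$ be a prime and let $\K = \overline{\F}_{\ell}$. Lift $\psi$ to $\overline{\mathbb{Q}}_{\ell}$, and take for $\omega_W$ a reduction of the oscillator representation over $\overline{\mathbb{Q}}_{\ell}$. We write $\eta_0$ for the correspondence over $\overline{\mathbb{Q}}_{\ell}$, and a bar for reduction modulo $\ell$.

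\begin{theorem}\label{thm:decomposition}
Suppose that $\dim W = r \le n_0$, and let $\tau$ be an irreducible representation of $\U(W)$ over $\overline{\mathbb{Q}}_{\ell}$. For every irreducible $\K$-representation $\sigma$ of $\U(W)$ we have
\begin{displaymath}
\big[\,\overline{\eta_0(W,\tau)} : \eta(W,\sigma)\big] = \left[\,\overline{\tau} : \sigma\right].
\end{displaymath}
All other composition factors of $\overline{\eta_0(W,\tau)}$ have rank less than $r$.
\end{theorem}
\begin{proof}
The idempotents $E_{S,B}$ are $\ell$-integral, so they commute with reduction. Hence the reduction has rank at most $r$, and it is killed by $E_{\xi'}$ for every frame $\xi'$ that is not isometric to $W$. With Theorem~\ref{thm:classification}, this gives the last statement.

Realize $W$ as a frame $\xi = (X,b)$. Let $g \in J_{\xi}$ act on $\omega_{\id}$ through $(g,g|_X)$ and on $\sigma$ through $g|_X$. By \eqref{eq:frame-part}, projection to the summand $\omega_{\id} \otimes \sigma$ gives isomorphisms of $J_{\xi}$-modules
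\begin{displaymath}
E_{\xi}\eta(W,\sigma) \cong E_{\xi}\Theta(W,\sigma) \cong \omega_{\id} \otimes \sigma.
\end{displaymath}
These modules are irreducible and pairwise non-isomorphic, as they are the simple $A_{\xi}$-modules. The same description holds for $\tau$ in characteristic zero. So the left-hand side of the desired formula is the multiplicity of $\omega_{\id} \otimes \sigma$ in $\omega_{\id} \otimes \overline{\tau}$, which is $[\overline{\tau} : \sigma]$.
\end{proof}

\subsection{Dimensions}

\subsubsection{Small representations}
Let $\dim W = r \le n_0$, let $\sigma$ be irreducible, and put $\pi = \eta(W,\sigma)$. The number $D = D(W,\sigma)$ of Theorem~\ref{thm:intro-dimension} equals $\dim \omega_W \cdot \dim \sigma / \size{\U(W)}$.

Let $S$ be isotropic of dimension $k > r$. For a representation $\pi'$ of $G$, write $\pi'[S] = \bigoplus_{\rk B = r} E_{S,B}\pi'$. Then $\omega_W[S]$ is the sum of the $\omega_T$ with $T \colon S \to W$ surjective. The proportion of such maps in $\Hom(S,W)$ is
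\begin{displaymath}
\theta_k = \prod_{i=k-r+1}^{k} \left(1 - Q^{-i}\right) \ge 1 - Q^{r-k},
\end{displaymath}
and $\U(W)$ permutes them freely. The composition factors of $\Theta(W,\sigma)$ other than $\pi$ have rank less than $r$. Therefore
\begin{equation}\label{eq:top-part}
\pi[S] \cong (\omega_W[S] \otimes \sigma)^{\U(W)}, \qquad \dim \pi[S] = \theta_k D,
\end{equation}
and this isomorphism commutes with the stabilizer of $S$ in $G$.

\begin{theorem}\label{thm:dimension}
We have $(1-Q^{r-n})D \le \dim \eta(W,\sigma) \le (1-Q^{r-n})^{-1}D$.
\end{theorem}
\begin{proof}
The lower bound is \eqref{eq:top-part} with $k = n$. For the upper bound, let $Y$ be maximal isotropic. An invariant vector in $\omega_W \otimes \sigma$ is determined by its components in $\omega_T \otimes \sigma$, where $T$ runs over representatives of the $\U(W)$-orbits in $\Hom(Y,W)$. Each $\omega_T$ has dimension $Q^{-nr}\dim \omega_W$. Counting the orbits by Burnside's lemma, we get
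\begin{displaymath}
\dim \pi \le \dim \Theta(W,\sigma) \le D \sum_{h \in \U(W)} Q^{-n \rk(h-1)}.
\end{displaymath}
If $h-1$ has image $I$, then it has kernel $I^{\perp}$. So $h$ is determined by $I$ and an isomorphism $W/I^{\perp} \to I$. The number of $h$ with $\rk(h-1) = j$ is thus at most the number of linearly independent $j$-tuples in $W$, which is at most $Q^{rj}$. The sum is therefore at most $\sum_{j \ge 0} Q^{(r-n)j}$.
\end{proof}

For a representation $\pi'$ and an element $g \in G$ of order invertible in $\K$, let $\chi_{\pi'}(g)$ be the complex value of the ordinary or Brauer character.

\begin{corollary}\label{cor:ratios}
Let $\pi = \eta(W,\sigma)$ have rank $r$. Suppose that $g \in G$ has order invertible in $\K$ and fixes pointwise an isotropic subspace $S$ of dimension $k > r$. Then
\begin{displaymath}
\left| \frac{\chi_{\pi}(g)}{\dim \pi} - \frac{\chi_{\omega_W}(g)}{\dim \omega_W} \right| \le 6Q^{r-k}.
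\end{displaymath}
\end{corollary}
\begin{proof}
The element $g$ preserves each $\omega_T$ with $T \in \Hom(S,W)$. By \eqref{eq:top-part}, its character ratios on $\pi[S]$ and on $\omega_W[S]$ are equal. These subspaces have $g$-stable complements. By Theorem~\ref{thm:dimension}, the complements account for proportions at most $2Q^{r-k}$ and $Q^{r-k}$ of the respective dimensions. Adding a summand that accounts for a proportion $\varepsilon$ of the total dimension changes a character ratio by at most $2\varepsilon$.
\end{proof}

For instance, if $q$ is odd and $g \in \Sp_{2n}(\F)$ is a transvection, then the character ratio of $\pi$ at $g$ has absolute value within $6q^{r-n}$ of $q^{-r/2}$.

\subsubsection{Representations that are not small}

\begin{theorem}\label{thm:threshold}
If $\rk \pi > n_0$, then $\dim \pi > q^{z(n)}/24$.
\end{theorem}
\begin{proof}
Choose a maximal isotropic subspace $Y$ and a form $B$ on $Y$ of rank $k > n_0$ with $E_{Y,B}\pi \ne 0$. Let $P$ be the stabilizer of $Y$ in $G$. Then $\dim \pi$ is at least the size of the $P$-orbit of $B$. Below, triples refer to the symplectic, unitary and quadratic cases for $V$, in this order.

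We have $\size{\GL_k(\E)} > Q^{k^2}/4$. By the order formulas for classical groups, the stabilizer in $\GL_k(\E)$ of a form of rank $k$ on $\E^k$ has order at most $\lambda Q^{k^2}q^{-z(k)}$, where $\lambda = 3, \frac{3}{2}, 1$. So the orbit of this form has more than $q^{z(k)}/(4\lambda)$ elements.

Either $k = n$, or $k = n-1$. In the second case $V$ is quadratic or $q = 2$, and there are at least $Q^{n-1}$ choices for the radical. The product $Q^{n-1}q^{z(n-1)}$ then equals $q^{z(n)}$ times $\frac{1}{2}, \frac{1}{2}, 1$. In both cases, the size of the $\GL(Y)$-orbit of $B$ exceeds $q^{z(n)}$ times $\frac{1}{24}, \frac{1}{12}, \frac{1}{4}$.

If $V$ is symplectic, then $P$ maps onto $\GL(Y)$. If $V$ is quadratic, its image contains all elements with square determinant. If $V$ is unitary, its image contains all elements with determinant in $\F^{\times}$, while every element of norm one is the determinant of an element fixing $B$; together these generate a subgroup of index at most $2$ in $\E^{\times}$. So in the last two cases the $\GL(Y)$-orbit is a union of at most two $P$-orbits of equal size. The result follows.
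\end{proof}

\begin{remark}
For $G = \Sp_{2n}(\F)$ this bound is optimal up to the constant. Indeed, $\K[G/P]$ has dimension $\prod_{i=1}^n (q^i+1) < 3q^{z(n)}$ and contains the regular representation of $Z_Y$, so it has a composition factor of rank $n$.
\end{remark}

\subsection{Non-abelian Gauss sums}\label{subsec:gauss}
We finish by making Theorem~\ref{thm:corner} explicit for a Weyl element. In this subsection $q$ is odd and $G = \Sp_{2n}(\F)$. Let $Y = \F^n$ be the standard Lagrangian subspace, and let $W = \F^r$ have Gram matrix $b$. We use the Schr\"odinger model. Thus $\omega_W$ is the space of functions on $\Mat_{r \times n}(\F)$, the line $\omega_T$ is spanned by the indicator function $\delta_T$, and the action of $\U(W)$ is normalized so that $h\delta_T = \delta_{hT}$. One of the two Weyl elements $w = \pm\left(\begin{smallmatrix} & I_n \\ -I_n & \end{smallmatrix}\right)$ acts by the Fourier transform
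\begin{displaymath}
w\delta_T = \gamma \sum_{T'} \psi\left(2\tr({}^tT' b T)\right) \delta_{T'},
\end{displaymath}
where $\gamma \in \K^{\times}$ is a constant with $\gamma^2 = \pm q^{-nr}$~\cite{Weil, Gerardin}.

Let $\pi = \eta(W,\sigma)$. If $T$ has rank $r$, then by \eqref{eq:top-part} the map $v \mapsto \sum_h \delta_{hT} \otimes \sigma(h)v$ induces an isomorphism $j_T \colon \sigma \to E_{Y,T^{\ast}b}\,\pi$.

\begin{corollary}\label{cor:gauss}
For all $T, T' \in \Mat_{r \times n}(\F)$ of rank $r$ we have
\begin{displaymath}
j_{T'}^{-1} \circ E_{Y,T'^{\ast}b} \circ \pi(w) \circ j_T = \gamma \sum_{h \in \U(W)} \psi\left(\tr(Ch)\right) \sigma(h), \qquad \text{where } C = 2\,T\,{}^tT'b.
\end{displaymath}
\end{corollary}
\begin{proof}
The left-hand side can be computed in $\Theta(W,\sigma)$, since the other composition factors are killed by both idempotents. Apply $w$ to $\sum_h \delta_{hT} \otimes \sigma(h)v$ and take the coefficient of $\delta_{T'}$.
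\end{proof}

The matrix $C$ may be singular. The right-hand side is then the orthogonal analogue of the degenerate Gauss sums that appear in the regularized Godement--Jacquet functional equation of~\cite{Zelingher}. By Theorem~\ref{thm:classification}, the formula applies to every irreducible representation of $\Sp_{2n}(\F)$ of rank less than $n$.

\appendix

\section{Symplectic and orthogonal groups in characteristic two}\label{app:even}
In this appendix $q$ is even and $\E = \F$. We supply the definitions under which Sections~\ref{sec:algebra} and~\ref{sec:results}, apart from Section~\ref{subsec:gauss}, apply without change. A quadratic form is called non-degenerate if its polarization is non-degenerate. Its radical is the set of vectors in the radical of the polarization on which it vanishes, and its rank is the codimension of the radical. A quadratic form of even rank is non-degenerate on every complement of its radical.

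If $V$ is symplectic, then $Z_S$ consists of the $z_a$ with $a$ symmetric. A form on $S$ now means a quadratic form $B$, with polarization $B(s,s')$, and
\begin{displaymath}
\psi_B(z_a) = \psi\Big(\sum_i a_{ii}B(s_i) + \sum_{i<j} a_{ij}B(s_i,s_j)\Big).
\end{displaymath}
If $V$ is quadratic, then $\form{\cdot}{\cdot}$ is the polarization, ``isotropic'' means totally singular, and $\Omega(V)$ is the kernel of the Dickson invariant. Here $Z_S$ consists of the $z_a$ with $a$ alternating, a form on $S$ means an alternating form, and $\psi_B$ is given by the same formula without the diagonal terms. In both cases \eqref{eq:abelianization}, \eqref{eq:standard}, (P1) and (P2) hold for the same reasons as before. Two further points need proof.

\begin{proposition}
Proposition~\ref{prop:oscillator} holds in both cases.
\end{proposition}
\begin{proof}
Let $V_1$ be a symplectic space with a Lagrangian subspace $L = \F^k$, and let $(V_2,\kappa)$ be a non-degenerate quadratic space. We use Weil's representation~\cite{Weil} of $\Sp(V_1)$ on the functions on $\Hom(L,V_2) = V_2^k$. The Levi subgroup $\GL(L)$ acts naturally, $Z_L$ acts at the point $x$ by $\psi_{x^{\ast}\kappa}$, and the $i$-th partial Weyl element acts by a scalar multiple of the Fourier transform in the variable $x_i \in V_2$. (If $V_2$ is written as a sum of planes, this is a tensor product of the linear and unitary Weil representations of~\cite{GT}.) These operators commute with the natural action of the orthogonal group of $V_2$.

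Suppose that $V = V_1$ and $W = V_2$. For $S \subset L$, let $\omega_T$ consist of the functions supported on the extensions of $T$ to $L$. The stabilizer of $S$ is generated by its elements that preserve $L$, together with partial Weyl elements that act trivially on $S$. Hence it permutes the $\omega_T$ as required, and we may transport the decomposition to all isotropic subspaces. The remaining assertions are clear.

Suppose that $V = V_2$ and $W = V_1 = L \oplus L^{\ast}$. A map $T \colon S \to W$ amounts to linear functionals $\lambda_1,\dots,\lambda_k,\mu_1,\dots,\mu_k$ on $S$, where the $\mu_i$ are the coordinates in $L$. Let $\omega_T$ consist of the functions $f$ on $V^k$ that are supported where $\form{x_i}{\cdot}|_S = \lambda_i$ for all $i$, and that satisfy
\begin{displaymath}
f(x+y) = \psi\Big(\sum_i \mu_i(y_i)\Big) f(x) \qquad \text{for all } y \in S^k.
\end{displaymath}
This gives a decomposition that has the right dimensions, is compatible with extension of $T$, and is equivariant for the orthogonal group. It is also equivariant for the generators of $\Sp(W)$. This is clear for $\GL(L)$. The $i$-th Fourier transform exchanges $\lambda_i$ and $\mu_i$. The element of $Z_L$ with matrix $(c_{ij})$ replaces $\mu_i$ by $\mu_i + \sum_j c_{ij}\lambda_j$, since $\kappa$ vanishes on $S$. Finally, on the support of $\omega_T$ the element $z_a \in Z_S$ translates $x_l$ by $\sum_{i,j} a_{ij}\lambda_l(s_j)s_i$. So it acts by the scalar $\psi(\sum_{i,j,l} a_{ij}\lambda_l(s_j)\mu_l(s_i)) = \psi_{T^{\ast}b}(z_a)$.
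\end{proof}

\begin{proposition}\label{prop:odd-rank}
If $V$ is symplectic, then every small representation of $G$ has even rank.
\end{proposition}
\begin{proof}
Suppose that $\pi$ has rank $r+1 \le n_0$ with $r$ even. Then $E_{S,B}\pi \ne 0$ for some form $B$ of rank $r+1$. Its restriction to a suitable $r$-dimensional subspace of $S$ is a frame $\xi = (X,b)$. Put $W = (X,b)$, and let $V'$ be as in \eqref{eq:stabilizer}. By (P2), we have an isomorphism of representations of $\Sp(V') \ltimes N_X$,
\begin{displaymath}
E_{\xi}\pi \cong \omega_{\id} \otimes \pi', \qquad \text{where } \pi' = \Hom_{N_X}(\omega_{\id}, E_{\xi}\pi).
\end{displaymath}
Let $S' \subset V'$ be isotropic. The form $b \perp 0$ on $X \oplus S'$ occurs in $\omega_{\id}$. So if a form $C$ on $S'$ occurs in $\pi'$, then $b \perp C$ occurs in $\pi$. Hence $C$ has rank at most $1$, and its polarization is zero. It follows that the elements $z_a \in \Sp(V')$ with $a$ alternating act trivially on $\pi'$.

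We have $\dim V' \ge 4$, and $\dim V' \ge 6$ if $q = 2$. Thus $\Sp(V')$ is simple and contains non-trivial elements of this kind, so it acts trivially on $\pi'$. Since $Z_S \subset \Sp(V') \ltimes N_X$, the form $B$ must then occur in $\omega_{\id} \subset \omega_W$. This contradicts $\rk \omega_W \le r$.
\end{proof}

\begin{remark}
The smaller value of $n_0$ for $q = 2$ cannot be avoided in general. The group $\Sp_6(2)$ has irreducible complex characters of degrees $7$, $15$, $21$, $21$ and $27$. They have rank $2$, because the quadratic forms of rank $3$ on $\F_2^3$ form a single orbit of size $28$, and rank at most $1$ forces triviality as in the proof above. The constituent of degree $35$ of the permutation character on $V$ also has rank $2$. These are six characters, while $\mathrm{O}_2^{+}(2)$ and $\mathrm{O}_2^{-}(2)$ have only five irreducible characters between them.
\end{remark}

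\end{document}
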